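# The Tits alternative for Helly groups, Garside groups and injective metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ act properly and coboundedly on an injective metric space. We prove that every subgroup of $G$ either contains a non-abelian free group or is finitely generated and virtually abelian. In particular, all Helly groups satisfy the Tits alternative. We prove the same for Garside groups, including those of infinite type with bounded height, and hence for all Artin groups of Euclidean type. These results follow from a dichotomy for arbitrary isometric actions on spaces of finite combinatorial dimension, and on their coarse analogues.

## 1. Introduction

Non-positively curved groups are expected to satisfy the alternative that Tits proved for linear groups [Ti]. This is known for:

- hyperbolic groups;
- cocompactly cubulated groups [SW, CS], with an extension to median spaces of finite rank [Fi];
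- hierarchically hyperbolic groups [DHS];
- groups acting on two-dimensional CAT(0) complexes with a bound on the orders of cell stabilisers [OP];
- Artin groups of spherical type [CW, Di], of FC type [MP], and of dimension two [Ma].

A metric space is *injective* if every family of closed balls $B(x_i,r_i)$ with $d(x_i,x_j)\le r_i+r_j$ has a common point. Injective spaces and their discrete analogues, Helly graphs, give a theory of non-positive curvature in all dimensions [La, CCGHO, Ha]. To my knowledge, the Tits alternative was open for Helly groups and even for Garside groups. The best general result in this direction is due to Haettel and Osajda [HaO]: a finitely generated group acting on a graph of finite combinatorial dimension has bounded orbits if each of its elements does. In particular, torsion subgroups of Helly groups are finite.

We call an isometric action *proper* if $\{g: d(o,go)\le R\}$ is finite for every point $o$ and every $R$.

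**Theorem A.** *Let $G$ act properly and coboundedly on an injective metric space. Then every subgroup of $G$ either contains a free group of rank two that is undistorted in $G$, or is finitely generated and virtually abelian.*

Theorem A applies to all Helly groups [CCGHO]. By [HuO], these include weak Garside groups of finite type, braid groups of well-generated complex reflection groups, and fundamental groups of complements of complexified finite simplicial arrangements. By [HHP], it also gives a new proof for hierarchically hyperbolic groups, including mapping class groups.

A *Garside lattice of height at most $n$* is a lattice $L$ with an automorphism $\sigma$ such that:

- $x<\sigma x$ for all $x$;
- for all $x,y$ there is $m$ with $x\le\sigma^m y$;
- every chain in an interval $[x,\sigma x]$ has at most $n+1$ elements.

The intervals may be infinite.

**Theorem B.** *Let $G$ act freely on a Garside lattice of height at most $n$, by automorphisms commuting with $\sigma$. Then every subgroup of $G$ either contains a non-abelian free group or is virtually $\mathbb Z^j$ with $j\le n$.*

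*In particular, every subgroup of a Garside group, or of an Artin group of Euclidean type, either contains a non-abelian free group or is finitely generated and virtually abelian.*

For Euclidean Artin groups this appears to be new at least in types $\widetilde E_6,\widetilde E_7,\widetilde E_8,\widetilde F_4$. The theorem also covers the Artin groups $A$ for which Haettel and Huang [HH] showed that $A\times\mathbb Z$ is Garside.

Both theorems come from a result that needs no properness or finite generation. Let $n\ge1$. Following Jørgensen and Lang [JL], a metric space $X$ is *$(n,\delta)$-hyperbolic* if for all points $x_i$, indexed by $I=\{\pm1,\dots,\pm(n+1)\}$, there is a permutation $\alpha\ne-\mathrm{id}$ of $I$ with
$$\sum_{i\in I} d(x_i,x_{-i})\le\sum_{i\in I} d(x_i,x_{\alpha(i)})+2\delta .$$
For $n=1$ this is Gromov hyperbolicity. For $\delta=0$ it says that $X$ has *combinatorial dimension* at most $n$ in the sense of Dress [Dr].

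For a finite non-empty set $S$ of isometries, and for an isometry $g$, put
$$\lambda(S)=\lim_{m\to\infty}\frac1m\max_{h\in S^m}d(o,ho),\qquad \tau(g)=\lambda(\{g\}).$$
These are the asymptotic joint displacement [BF] and the stable translation length.

**Theorem C.** *Let a group $G$ act by isometries on an $(n,\delta)$-hyperbolic space. Then one of the following holds.*

1. *$G$ contains a free group of rank two whose orbit maps are quasi-isometric embeddings.*
2. *There are a finite-index subgroup $G_0$, a constant $D$, and a map $\chi:G_0\to\mathbb R^n$ whose coordinates are homogeneous quasimorphisms, such that*
$$\tau(g)=\|\chi(g)\|_\infty,\qquad \lambda(S)\le\max_{s\in S}\|\chi(s)\|_\infty+D$$
*for all $g\in G_0$ and all finite non-empty $S\subset G_0$. If $\delta=0$, then $\chi$ is a homomorphism and $D=0$.*

**Theorem D.** *Let $G$ act by isometries on a space of combinatorial dimension at most $n$ whose metric is integer-valued. Then either conclusion 1 of Theorem C holds, or a finite-index subgroup of $G$ maps onto $\mathbb Z^j$, with $j\le n$, in such a way that every finitely generated subgroup of the kernel has bounded orbits.*

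These results do not settle the alternative for all CAT(0) groups or for all Artin groups. The Euclidean plane, for example, is not $(n,\delta)$-hyperbolic for any $n$ and $\delta$.

**Method.** We treat $d(x,y)$ as the logarithm of the absolute value of a bilinear form. Then $(n,\delta)$-hyperbolicity plays the role of a bound on the Witt index. There is no vector space, but an ultrapower carries an orthogonality relation whose isotropic subspaces satisfy a chain condition. This is enough to imitate the linear theory. In the irreducible case we play ping-pong with limit operators of minimal image, in the spirit of Tits and Furstenberg. In the reducible case we pass to subquotients and use induction.

## 2. Systems and their rank

### 2.1. Frames

A *$G$-system* consists of two $G$-sets $A,B$ and a $G$-invariant function $f:A\times B\to\mathbb R\cup\{-\infty\}$. It has one of two types, and the type is part of the data. In *linear type* there is no further condition. In *symmetric type*, $A=B$ and $f$ is symmetric. The main example is a metric space $(X,X,d)$, in symmetric type.

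Fix $K\ge0$. A *frame* of size $m$ is a list $(a_i,b_i)_{i=1}^m$ in $A\times B$ for which there are real *weights* $r_i,s_i$ with
$$f(a_i,b_i)=r_i+s_i,\qquad f(a_i,b_j)<r_i+s_j-K\quad(i\ne j).\tag{2.1}$$
In symmetric type we also require
$$f(a_i,a_j)<r_i+r_j-K,\qquad f(b_i,b_j)<s_i+s_j-K\quad(i\neq j).\tag{2.2}$$
The *rank*, or *$K$-rank*, is the supremum of the sizes of frames. It is zero exactly when $f\equiv-\infty$. In linear type with $K=0$, this is the tropical rank of [DSS].

Write $a\perp b$ if $f(a,b)=-\infty$. For sets, $Y\perp Z$ means that all pairs are orthogonal, and $Y\not\perp Z$ is its negation. We write $Y^\perp$ for the set of elements on the other side that are orthogonal to $Y$.

In symmetric type, a set $Y$ is *isotropic* if $Y\perp Y$. In linear type, we call **every** subset of $A$ or of $B$ isotropic. An element $b$ is isotropic if $\{b\}$ is.

**Lemma 2.1.** *Let $(a_i,b_i)$ be a list satisfying (2.1) for some weights, with the set of all $a_i$ isotropic. Let $(a'_j,b'_j)$ be a frame. Suppose that $a_i\perp b'_j$ for all $i,j$, and in symmetric type that also $a_i\perp a'_j$. Then the two lists together form a frame.*

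*Proof.* Replace $r_i$ by $r_i-T$ and $s_i$ by $s_i+T$. This preserves (2.1) within the first list. Every other required inequality involving some $a_i$ has left side $-\infty$. Every other required inequality involving some $b_i$ holds for large $T$. ∎

A *ladder* is a list $(a_i,b_i)_{i=1}^m$ with $a_i\not\perp b_i$ for all $i$, and $a_i\perp b_j$ for $i<j$. Apply Lemma 2.1 repeatedly, exchanging $A$ and $B$ if necessary. This gives:

**(L)** *If the $a_i$ or the $b_i$ of a ladder form an isotropic set, then its length is at most the rank.*

For the rest of Sections 2–4, the system has finite rank $n\ge1$.

### 2.2. Norms and length

Choose a frame of size $n$. Let $A_0$ be the set of its $a_i$ and $B_0$ the set of its $b_i$. In symmetric type, replace both by their union. Choose $c>K+\max_i\max(|r_i|,|s_i|)$, and define
$$\nu(a)=c+\max_{b\in B_0}f(a,b),\qquad \nu(b)=c+\max_{a\in A_0}f(a,b).$$
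We call $A_0,B_0$ *norming sets*, and think of $\nu$ as the logarithm of a norm.

**Lemma 2.2.** *For all $a\in A$ and $b\in B$ we have $f(a,b)\le\nu(a)+\nu(b)$. In particular $A_0^\perp=A^\perp$ and $B_0^\perp=B^\perp$.*

*Proof.* Otherwise $f(a,b)=r+s$ for some reals $r>\nu(a)$ and $s>\nu(b)$. By the choice of $c$, adding $(a,b)$ with weights $r,s$ gives a frame of size $n+1$. ∎

The *length function* of the system is
$$\ell(g)=2c+\max_{a\in A_0,\,b\in B_0}f(a,gb)=c+\max_{b\in B_0}\nu(gb)=c+\max_{a\in A_0}\nu(g^{-1}a).$$
Lemma 2.2 and the invariance of $f$ give
$$\nu(gb)\le\ell(g)+\nu(b),\qquad \nu(g^{-1}a)\le \ell(g)+\nu(a),\qquad \ell(gh)\le\ell(g)+\ell(h).\tag{2.3}$$
Since $-\infty<\ell(1)\le\ell(g)+\ell(g^{-1})$, the function $\ell$ is real-valued. In symmetric type $\ell(g)=\ell(g^{-1})$. For a metric space, $\ell(g)=d(o,go)+O(1)$.

We also have $f(a,gb)\le\nu(a)+\ell(g)+\nu(b)$. Suppose that restricting $f$ to invariant subsets gives a system, of either type, of finite positive rank. Its length function $\ell'$ therefore satisfies
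$$\ell'\le\ell+\text{const}.\tag{2.4}$$

For a subadditive function $\ell$ on $G$, put $\lambda_\ell(S)=\lim_m\frac1m\max_{S^m}\ell$.

A *Schottky pair* is a pair $x,y\in G$ for which there is $C$ such that $\ell(w(x,y))\ge|w|-C$ for every reduced word $w$. Only finitely many reduced words can then represent the identity, so $x$ and $y$ freely generate a free group. For a metric space, the orbit maps of this group are quasi-isometric embeddings.

### 2.3. The ultrapower

First replace $A,B$ by $A\times\mathbb R$ and $B\times\mathbb R$. We write their elements as $a+r$ and $b+s$, and put $f(a+r,b+s)=f(a,b)+r+s$. This changes neither the rank nor $\ell$.

Fix a non-principal ultrafilter on $\mathbb N$. Limits over the index $k$, and the phrase "almost all $k$", refer to this ultrafilter. Let $\hat A$ be the set of sequences $a=(a_k)$ in $A$ for which $\lim\nu(a_k)$ is finite. Define $\hat B$ in the same way, and put
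$$f(a,b)=\lim f(a_k,b_k)\in\mathbb R\cup\{-\infty\}.$$
This is a $G$-system of the same type. It contains $A_0$ and $B_0$ as constant sequences.

Its rank is again $n$. Indeed, the inequalities in a frame are strict, so a frame in $(\hat A,\hat B)$ gives one in $(A,B)$ for almost all $k$, after a small change of the weights $s_i$.

We keep the same norming sets and the same $\ell$. Now $\nu$ is finite everywhere. Thus no element of $\hat A$ is orthogonal to $B_0$, and no element of $\hat B$ is orthogonal to $A_0$.

We will use the usual diagonal principle:

**(D)** *For each $k$, let $E_k^1\supset E_k^2\supset\cdots$ be sets. Suppose that, for every $M$, the set $E_k^M$ is non-empty for almost all $k$. Then there is a sequence $(e_k)$ such that, for every $M$, we have $e_k\in E_k^M$ for almost all $k$.*

To see this, choose $e_k$ in the last non-empty set among $E_k^1,\dots,E_k^k$, whenever there is one.

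From now on, orthogonals are taken in $\hat A$ and $\hat B$. The *span* of $Y$ is $\langle Y\rangle=Y^{\perp\perp}$, and $Y$ is *closed* if $Y=\langle Y\rangle$. We have $\langle Y\rangle^\perp=Y^\perp$, and the span of an isotropic set is isotropic.

**Lemma 2.3.**

1. *A chain of closed isotropic subsets of $\hat B$ has at most $n+1$ terms.*
2. *If $p\subset\hat B$ is closed and isotropic, there is a finite set $F\subset p^\perp$ such that every isotropic element of $F^\perp$ lies in $p$.*

*Proof.* (1) Given $p_0\supsetneq\dots\supsetneq p_m$, choose $b_i\in p_{i-1}\setminus p_i$ and $a_i\in p_i^\perp$ with $a_i\not\perp b_i$. This is a ladder, so (L) gives $m\le n$.

(2) In linear type, put $J=\hat B$ and $F_0=\emptyset$.

In symmetric type, let $J$ be a maximal isotropic set containing $p$. Choose $a_1,a_2,\ldots\in J$ for as long as the sets $\{a_1,\dots,a_i\}^\perp$ can be made to decrease strictly. Witnesses $b_i$ for these decreases form a ladder with the $a_i$, so the process stops by (L). We obtain a finite $F_0\subset J\subset p^\perp$ with $F_0^\perp=J^\perp$. By maximality of $J$, every isotropic element of $F_0^\perp$ lies in $J$.

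In both types, now choose $a_1,a_2,\ldots\in p^\perp$ for as long as $J\cap\{a_1,\dots,a_i\}^\perp$ can be made to decrease strictly. The witnesses lie in $J$, so this process also stops. We obtain a finite $F_1\subset p^\perp$ with $J\cap F_1^\perp=p$. Take $F=F_0\cup F_1$. ∎

## 3. Irreducible systems

Call the system *reducible* if there are a finite-index subgroup $G_1\le G$ and elements $a\in\hat A$, $b\in\hat B$ with $a\perp G_1b$, where in symmetric type we require $a=b$. Otherwise call it *irreducible*.

The next lemma takes the place of Zariski density.

**Lemma 3.1.** *Suppose the system is irreducible. Let $b\in\hat B$, and let $E\subset\hat A$ be finite. In symmetric type, assume that $b$ is isotropic and $E=\{b\}$. Then there are $h_1,\dots,h_4\in G$ such that $h_ia\not\perp h_jb$ for all $a\in E$ and all $i\ne j$.*

*Proof.* We may assume that ladders with all $b_i\in Gb$ have length at most some $N$. In linear type this is (L). In symmetric type, if the conclusion fails, no four elements of $Gb$ are pairwise non-orthogonal. By Ramsey's theorem, a sufficiently long ladder would then have a subladder of length $n+1$ whose $b_i$ form an isotropic set, contrary to (L).

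Call a set of the form $Gb\cap F^\perp$, with $F\subset\hat A$, a *flat*. Intersections and translates of flats are flats. As in Lemma 2.3(1), a chain of flats has at most $N+1$ terms. Define the *height* of a flat as the largest number of terms in a chain of flats strictly below it.

Choose a finite-index subgroup $G_1$ for which the smallest flat $Z$ containing $G_1b$ has minimal height. Note that $Z$ is $G_1$-invariant.

*Claim. The orbit $G_1b$ is not covered by finitely many flats properly contained in $Z$.*

Suppose it is. Choose such a cover $\mathcal F$ whose largest height $h$ is minimal and which, subject to this, has the fewest members of height $h$. Let $Y\in\mathcal F$ have height $h$. By minimality, $Y$ meets $G_1b$.

Let $g\in G_1$. Then $Y\subset gY'$ for some $Y'\in\mathcal F$. Otherwise we could replace $Y$ by the flats $Y\cap gY'$, for $Y'\in\mathcal F$, which all have smaller height. Comparing heights gives $Y=gY'$.

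Thus $Y$ has only finitely many $G_1$-translates. One of them, say $Y''$, contains $b$. Its stabiliser $G_2$ in $G_1$ has finite index, and $G_2b\subset Y''\subsetneq Z$. This contradicts the choice of $G_1$ and proves the claim.

Using the claim, choose $g_1,g_2,\ldots\in G_1$ inductively so that $g_jb$ avoids every flat other than $Z$ that is generated by a subset of $\{g_1b,\dots,g_{j-1}b\}$.

Let $a\in G_1E$. By irreducibility, $Z\not\subset a^\perp$. The points $g_jb$ lying in $a^\perp$, taken in order, therefore generate a strictly increasing chain of flats. So there are at most $N+1$ of them.

Call a pair $\{i,j\}$ bad if $g_ia\perp g_jb$ or $g_ja\perp g_ib$ for some $a\in E$. Among the indices $1,\dots,M$ there are $O(M)$ bad pairs, so only $O(M^3)$ four-element subsets contain a bad pair. For large $M$, some four-element subset contains none. ∎

**Proposition 3.2.** *If the system is irreducible and $\ell(g)+\ell(g^{-1})$ is unbounded, then $G$ contains a Schottky pair.*

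*Proof.* Regard $G$ as the constant sequences in $G^{\mathbb N}$. For $u,v\in G^{\mathbb N}$, put $\ell(u)=\lim\ell(u_k)$ and
$$(u\,|\,v)=\lim\big(\ell(u_k)+\ell(v_k)-\ell(u_kv_k)\big)\in[0,\infty].$$
We view $u$ as a normalised limit operator, with image and coimage
$$\operatorname{Im}u=\{(u_kb-\ell(u_k))_k: b\in B_0\}\cap\hat B,$$
$$\operatorname{Co}u=\{(u_k^{-1}a-\ell(u_k))_k: a\in A_0\}\cap\hat A .$$
By the definition of $\ell$, these finite sets are non-empty, and $\nu$ tends to $-\infty$ along the discarded sequences. We need three facts.

**(a)** *For $h\in G$, the conditions $(uh\,|\,v)<\infty$, $(u\,|\,hv)<\infty$ and $\operatorname{Co}u\not\perp h\operatorname{Im}v$ are equivalent.*

Indeed, $\ell(u_khv_k)=2c+\max_{A_0\times B_0} f(u_k^{-1}a,hv_kb)$, and multiplication by $h$ changes $\ell$ by a bounded amount.

**(b)** *If $(u\,|\,v)<\infty$, then $\operatorname{Im}(uv)\subset\langle\operatorname{Im}u\rangle$.*

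For $a\in A$ and $g\in G$, put $\beta(a,g)=\nu(g^{-1}a)-\ell(g)$. An element $a\in\hat A$ is orthogonal to $\operatorname{Im}u$ exactly when $\lim\beta(a_k,u_k)=-\infty$. By (2.3),
$$\beta(a,gh)\le\beta(a,g)+\big(\ell(g)+\ell(h)-\ell(gh)\big),\tag{3.1}$$
and (b) follows.

**(c)** *In symmetric type, $\operatorname{Co}u=\operatorname{Im}u^{-1}$, and $\operatorname{Im}u$ is isotropic if $\ell(u)=\infty$.*

The second assertion holds because $f(u_kb,u_kb')=f(b,b')$.

*Step 1: a minimal image.* By hypothesis there is $v_0$ with $(v_0^{-1}|\,v_0)=\infty$. The closed set $p_0=\langle\operatorname{Im}v_0\rangle$ is isotropic. By (a) it is orthogonal to the non-empty set $\operatorname{Co}v_0^{-1}$. Hence it does not contain $\operatorname{Im}1=B_0-\ell(1)$.

By Lemma 2.3(1), we can choose $v$ such that $p=\langle\operatorname{Im}v\rangle$ is minimal among the sets of this form contained in $p_0$. Put
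$$\Omega=\{w\in G^{\mathbb N}:\operatorname{Im}w\subset p\}.$$
By minimality, $\langle\operatorname{Im}w\rangle=p$ for every $w\in\Omega$. Moreover $(v\,|\,v^{-1})=\infty$, since otherwise (b) would give $\operatorname{Im}1\subset p$.

*Step 2: an element lying in $\Omega$ together with its inverse.* Choose $a\in\operatorname{Co}v$ and $b\in\operatorname{Im}v^{-1}$. In symmetric type take $a=b$, which is possible and gives an isotropic element by (c). Lemma 3.1 provides $t\in G$, namely $h_1^{-1}h_2$, with $a\not\perp tb$ and $a\not\perp t^{-1}b$. By (a), $(v\,|\,t^{\pm1}v^{-1})<\infty$.

Put $g=vtv^{-1}$. Then $g^{\pm1}\in\Omega$ by (b). Also $\ell(g^{\pm1})=\infty$, because $\ell(v_k)+\ell(v_k^{-1})\to\infty$.

*Step 3: transversality.* Now choose any $b\in p$ and apply Lemma 3.1 again. In linear type, let $E$ consist of one element of $\operatorname{Co}g$ and one of $\operatorname{Co}g^{-1}$. In symmetric type, take $E=\{b\}$, and note that $b\in p=\langle\operatorname{Co}g^{\pm1}\rangle$. In both types we obtain $h_1,\dots,h_4\in G$ with
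$$\operatorname{Co}g^{\varepsilon}\not\perp h_i^{-1}h_jb\qquad(\varepsilon=\pm1,\ i\ne j).$$
Let $U$ be the finite set of all $g^{\varepsilon}h_i^{-1}h_j$ with $\varepsilon=\pm1$ and $i\ne j$. Each $u\in U$ lies in $\Omega$ by (b), and has $\ell(u)=\infty$. Since $b\in\langle\operatorname{Im}w\rangle$ for every $w\in\Omega$, fact (a) gives
$$(u\,|\,w)<\infty\qquad\text{for all }u\in U,\ w\in\Omega.\tag{3.2}$$

*Step 4: a uniform bound.* Take $F\subset p^\perp$ from Lemma 2.3(2). For integers $M\ge1$, put
$$O_k^M=\{w\in G:\ \ell(w)\ge M,\ \ \beta(a_k,w)\le-M\text{ for all }a\in F\}.$$
We claim that there is $M$ such that, for almost all $k$,
$$\ell(u_kw)\ge\ell(u_k)+\ell(w)-M\qquad\text{for all }u\in U,\ w\in O_k^M.\tag{3.3}$$
Otherwise, apply (D) to the sets of $w\in O_k^M$ that violate (3.3). We obtain $w\in G^{\mathbb N}$ with $\ell(w)=\infty$, with $F\perp\operatorname{Im}w$, and with $(u\,|\,w)=\infty$ for some $u\in U$. The set $\operatorname{Im}w$ is isotropic, so the choice of $F$ gives $w\in\Omega$. This contradicts (3.2).

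*Step 5: ping-pong.* Fix this $M$. Fix $k$ such that (3.3) holds and $u_k\in O_k^{2M}$ for all $u\in U$; almost every $k$ will do. By (3.1) and (3.3),
$$w\in O_k^M\quad\Longrightarrow\quad u_kw\in O_k^M\ \text{ and }\ \ell(u_kw)\ge\ell(w)+M.$$
Hence every product of $m\ge1$ elements of $\{u_k:u\in U\}$ has $\ell\ge m$.

Put $x=h_1g_kh_2^{-1}$ and $y=h_3g_kh_4^{-1}$. In a reduced word in $x$ and $y$, consecutive factors $g_k^{\pm1}$ are separated by some $h_i^{-1}h_j$ with $i\neq j$. So a reduced word of length $m\ge1$ equals $h_i\,z\,h_j^{-1}$ for some $i,j$, where $z$ is a product of $m$ elements $u_k$. Its $\ell$-value is therefore at least $m-C$, with $C$ independent of the word. ∎

The next lemma treats the bounded case.

**Lemma 3.3.** *Suppose that $\ell(g)+\ell(g^{-1})\le D$ for all $g$. Then there is a homogeneous quasimorphism $\chi$ with $|\chi-\ell|\le D$. If $K=0$, it can be taken to be a homomorphism.*

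*Proof.* We have $\ell(gh)\ge\ell(g)-\ell(h^{-1})\ge\ell(g)+\ell(h)-D$. So $\ell$ is a quasimorphism of defect at most $D$, and we take its homogenisation. In symmetric type $\ell$ is bounded and $\chi=0$. It remains to treat linear type with $K=0$.

Call a function on $G\times G$, with values in a compact metric space, *stable* if its two iterated limits along any two sequences agree whenever both exist. Passing to subsequences shows that a continuous function of finitely many stable functions is stable.

For $a\in A_0$ and $b\in B_0$, we claim that
$$\phi_{ab}(g,h)=f(g^{-1}a,hb)-\ell(g)-\ell(h)\in[-\infty,0]$$
is stable. Suppose instead that it has iterated limits $\alpha'<\alpha$. Fix $\eta>0$ with $\alpha'<\alpha-\eta$. Let $m=n+1$ and $0<\epsilon<\eta/(3m+1)$.

Choose terms alternately from the two sequences, each sufficiently far out, and reverse their order if necessary. This gives an $m\times m$ matrix $T_{ij}=\phi_{ab}(g_i,h_j)$ with
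$$|T_{ij}-\alpha|<\epsilon\quad(i\ge j),\qquad T_{ij}<\alpha-\eta\quad(i<j).$$
Put $r_i=3\epsilon i$ and $s_j=T_{jj}-3\epsilon j$. Then $T_{ii}=r_i+s_i$, and $T_{ij}<r_i+s_j$ for $i\ne j$. So the pairs $(g_i^{-1}a,h_ib)$, with weights $r_i+\ell(g_i)$ and $s_i+\ell(h_i)$, form a frame of size $n+1$. This contradiction proves the claim.

It follows that the bounded function $\phi(g,h)=\ell(gh)-\ell(g)-\ell(h)=2c+\max\phi_{ab}(g,h)$ is stable. Put $\psi_g(h)=\ell(gh)-\ell(h)$, which lies in $[\ell(g)-D,\ell(g)]$. Then
$$\psi_g(xy)=\phi(gx,y)-\phi(x,y)+\psi_g(x)$$
is stable as a function of $(x,y)$. By Grothendieck's double limit criterion [Gr], $\psi_g$ is weakly almost periodic.

The weakly almost periodic functions on any group carry a translation-invariant mean $\mathfrak m$, by Ryll-Nardzewski's theorem (see [Gl, §3.1]). Since $\psi_{gg'}(h)=\psi_g(g'h)+\psi_{g'}(h)$, the map $\chi(g)=\mathfrak m(\psi_g)$ is a homomorphism. It is within $D$ of $\ell$. ∎

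## 4. Reducible systems

The joint spectral radius of a set of block triangular matrices is determined by the diagonal blocks. We need the following analogue.

**Lemma 4.1.** *Let $\emptyset=F_0\subset F_1\subset\dots\subset F_q$ be finite subsets of $\hat A$. Suppose that the sets $W_i=F_i^\perp$ are $G$-invariant and that $W_q=\emptyset$. Put $N_i(b)=\max_{a\in F_i}f(a,b)$. Let $\ell_1,\dots,\ell_q:G\to\mathbb R$ be subadditive functions with*
$$N_i(gb)\le\ell_i(g)+N_i(b)\qquad(g\in G,\ b\in W_{i-1}).$$
*Then $\lambda_\ell(S)\le\max_i\lambda_{\ell_i}(S)$ for every finite non-empty $S\subset G$.*

*Proof.* Let $\mu=\max_i\lambda_{\ell_i}(S)$. We prove the following by descending induction on $i$.

$(*_i)$ For every $t>\mu$ there is $C$ such that $\nu(gb)\le\nu(b)+tm+C$ for all $m\ge1$, $g\in S^m$ and $b\in W_i$.

The statement $(*_q)$ is vacuous, and $(*_0)$ applied to $b\in B_0$ proves the lemma.

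Assume $(*_i)$, and let $t>\mu$. Using $(*_i)$ for a number between $\mu$ and $t$, choose $L$ such that
$$\ell_i(g)\le tL,\qquad \nu(gb)\le\nu(b)+tL-1\qquad(g\in S^L,\ b\in W_i).\tag{4.1}$$
We claim that there is $M$ such that, for all $b\in\hat B$ and $g\in S^L$,
$$N_i(b)\le\nu(b)-M\quad\Longrightarrow\quad\nu(gb)\le\nu(b)+tL.\tag{4.2}$$
Otherwise, since $S^L$ is finite, a single $g\in S^L$ has counterexamples $b$ for every $M$. We can normalise them so that $\nu(b)=0$. Then, for every $M$, the set
$$E_k^M=\{b\in B:\ |\nu(b)|\le 1/M,\ \ \nu(gb)\ge tL,\ \ f(a_k,b)\le1-M\text{ for all }a\in F_i\}$$
is non-empty for almost all $k$. By (D), there is $b\in W_i$ with $\nu(b)=0$ and $\nu(gb)\ge tL$. This contradicts (4.1) and proves the claim.

Now let $b\in W_{i-1}$, and put $b^{(j)}=g_j\cdots g_1b$ with $g_1,g_2,\ldots\in S^L$. Below, the constants do not depend on $b$, on $j$ or on the $g$'s. By the hypothesis and Lemma 2.2,
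$$N_i(b^{(j)})\le N_i(b)+jtL\le\nu(b)+jtL+C_1.$$
If the premise of (4.2) holds for $b^{(j)}$, then $\nu(b^{(j+1)})\le\nu(b^{(j)})+tL$. If it fails, then $\nu(b^{(j)})<N_i(b^{(j)})+M$, and (2.3) gives
$$\nu(b^{(j+1)})\le\nu(b)+(j+1)tL+C_2,$$
where we may take $C_2\ge0$. By induction on $j$, we get $\nu(b^{(j)})\le\nu(b)+jtL+C_2$ for all $j$. Fewer than $L$ further letters of $S$ change this estimate by a bounded amount. This proves $(*_{i-1})$. ∎

**Theorem 4.2.** *Suppose that a $G$-system of finite rank $n\ge1$ has no Schottky pair. Then there are a finite-index subgroup $G_0$, homogeneous quasimorphisms $\chi_1,\dots,\chi_q:G_0\to\mathbb R$ with $1\le q\le n$, and constants $C,D$, such that*
$$\chi_i\le\ell+C\ \text{ on }G_0,\qquad \lambda_\ell(S)\le\max_{i}\max_{s\in S}|\chi_i(s)|+D$$
*for every finite non-empty $S\subset G_0$. If $K=0$, the $\chi_i$ are homomorphisms and $D=0$.*

*Proof.* Suppose first that the system is irreducible. By Proposition 3.2, Lemma 3.3 applies and gives $\chi$ within $D$ of $\ell$. Then $\lambda_\ell(S)\le\max_S\ell\le\max_S\chi+D$. If $\chi$ is a homomorphism, then $\lambda_\ell(S)=\max_S\chi$.

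For reducible systems we use induction on $n$, first in linear type and then in symmetric type. After passing to a finite-index subgroup, we have $a\perp Gb$, with $a=b$ in symmetric type. Put
$$Q=(Ga)^\perp,\qquad P=Q^\perp.$$
These sets are non-empty and $G$-invariant, and $P^\perp=Q$.

*Linear type.* Consider the linear systems $(P,\hat B)$ and $(\hat A,Q)$. Their ranks $n_1,n_2$ are positive, and $n_1+n_2\le n$ by Lemma 2.1. Let $\ell_1,\ell_2$ be their length functions, and let $A_1\subset P$ and $A_2\subset\hat A$ be their norming sets on the $A$-side. By Lemma 2.2,
$$A_1^\perp=Q,\qquad (A_1\cup A_2)^\perp=Q\cap\hat A^\perp=\emptyset.$$
By (2.3) for the two subsystems, Lemma 4.1 applies with $F_1=A_1$ and $F_2=A_1\cup A_2$. Hence
$$\lambda_\ell(S)\le\max\big(\lambda_{\ell_1}(S),\lambda_{\ell_2}(S)\big).$$

*Symmetric type.* Here $P=\langle Gb\rangle$ is isotropic, so $P\subset Q$. Consider the **linear** system $(P,\hat B)$, of rank $n_1\ge1$, and the **symmetric** system $(Q,Q)$, of rank $n_2\ge0$. Again $n_1+n_2\le n$ by Lemma 2.1.

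Let $A_1\subset P$ and $B_1\subset\hat B=\hat A$ be norming sets for the first system, with length function $\ell_1$. If $n_2>0$, let $A_2\subset Q$ be a norming set for the second, with length function $\ell_2$. By Lemma 2.2,
$$A_1^\perp=Q,\qquad (A_1\cup A_2)^\perp=Q\cap Q^\perp=P,\qquad (A_1\cup A_2\cup B_1)^\perp=\emptyset .$$
Lemma 4.1 applies to these three sets, with the functions $\ell_1$, $\ell_2$ and $g\mapsto\ell_1(g^{-1})$. Hence
$$\lambda_\ell(S)\le\max\big(\lambda_{\ell_1}(S),\lambda_{\ell_2}(S),\lambda_{\ell_1}(S^{-1})\big).$$
If $n_2=0$, then $Q=P$, and we omit $A_2$ and $\ell_2$.

*Conclusion in both types.* By (2.4), the subsystems have no Schottky pair. The theorem holds for them, by induction or by the linear case already proved. Intersect the resulting finite-index subgroups, and combine the lists of quasimorphisms. The combined list has at most $n_1+n_2\le n$ members. The first required inequality follows from (2.4). The second follows from the displayed bounds, since $|\chi_i(s^{-1})|=|\chi_i(s)|$. ∎

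### Proof of Theorem C

Consider a frame of size at least $2$ in a metric space. Let $z$ be one of its entries, with weight $w$, and let $(a_i,b_i)$ be another pair of the frame. Then
$$r_i+s_i\le d(a_i,z)+d(z,b_i)<r_i+s_i+2w-2K.$$
So **all weights exceed $K$**.

Take $K=\delta$, and suppose there is a frame of size $n+1$. Write $x_i=a_i$ and $x_{-i}=b_i$, with weights $w_{\pm i}$. Then $d(x_i,x_j)<w_i+w_j-\delta$ whenever $j\ne-i$, including when $j=i$. A permutation $\alpha\neq-\mathrm{id}$ differs from $-\mathrm{id}$ at two or more indices, so
$$\sum_i d(x_i,x_{\alpha(i)})<2\sum_iw_i-2\delta=\sum_id(x_i,x_{-i})-2\delta.$$
Thus an $(n,\delta)$-hyperbolic space has $\delta$-rank at most $n$. The rest of the proof uses only this bound, so **Theorem C holds for every metric space of $\delta$-rank at most $n$**.

A Schottky pair gives conclusion 1. Otherwise apply Theorem 4.2, and pad $(\chi_1,\dots,\chi_q)$ with zeros to obtain $\chi$. This gives the bound on $\lambda(S)$.

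Applying $\chi_i\le\ell+C$ to $g^{\pm m}$ and letting $m\to\infty$ gives $\|\chi(g)\|_\infty\le\tau(g)$. Applying the bound on $\lambda$ to $S=\{g^m\}$ gives $m\tau(g)\le m\|\chi(g)\|_\infty+D$, and hence the reverse inequality. ∎

## 5. Injective spaces

Let $\Delta(X)$ be the set of $1$-Lipschitz functions $\varphi:X\to\mathbb R$ with $\varphi(x)+\varphi(y)\ge d(x,y)$ for all $x,y$. Call $\varphi$ *extremal* if $\varphi(x)=\sup_y(d(x,y)-\varphi(y))$ for all $x$.

We use two standard facts ([Dr], [La, §3]; see also [Ha, §3]).

- There is a retraction of $\Delta(X)$ onto the extremal functions that is $\operatorname{Isom}(X)$-equivariant and $1$-Lipschitz for the supremum distance.
- If $X$ is injective, the extremal functions are exactly the functions $d(x,\cdot)$.

**Lemma 5.1.** *Let $S=S^{-1}$ be a finite non-empty set of isometries of a metric space $X$, and let $t>\lambda(S)$. Then there is an extremal function $\varphi$ with $\|\varphi\circ s-\varphi\|_\infty\le t$ for all $s\in S$. If $X$ is injective, some point is moved at most $t$ by every $s\in S$.*

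*Proof.* Put
$$\varphi_0(x)=\sup_h\big(d(x,ho)-t|h|_S\big),$$
where $h$ ranges over the group generated by $S$. This is finite because $t>\lambda(S)$. It is $1$-Lipschitz and at least $d(o,\cdot)$, so it lies in $\Delta(X)$. Multiplication by $s\in S$ changes word length by at most one, so $\|\varphi_0\circ s-\varphi_0\|_\infty\le t$. Now apply the two facts above. ∎

### Proof of Theorem A

Let $X$ be the injective space, and choose $\rho$ such that every point is within $\rho$ of $Go$. Put $\pi(R)=\#\{g\in G: d(o,go)\le R\}$. Then
$$\#\{g\in G:d(x,gx)\le R\}\le\pi(R+2\rho)\qquad\text{for all }x\in X.\tag{5.1}$$

*Step 1: $X$ has finite $K$-rank for $K=2\rho+1$.* (Compare the study of injective hulls in [JL].) Take a frame of size $m\ge2$. For $t\in[-K/2,K/2]^m$, consider the $2m$ balls
$$B(a_i,r_i+t_i),\qquad B(b_i,s_i-t_i).$$
Their radii are positive. For any two of them, the sum of the radii is at least the distance between the centres.

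Let $z$ be a common point of these balls for $t=0$. For any $t$, the pairwise inequalities remain true if we add the ball $B(z,K/2)$. So there is a point $z_t$ in all $2m+1$ balls. Since $d(a_i,b_i)=r_i+s_i$, we have $d(z_t,a_i)=r_i+t_i$.

The $2^m$ points $z_t$ with $t\in\{\pm K/2\}^m$ are therefore pairwise at least $K$ apart, and they lie in $B(z,K/2)$. Approximating them and $z$ by orbit points gives $2^m\le\pi(K/2+2\rho)$. So the $K$-rank is finite. Call it $n$.

*Step 2: the alternative.* Apply Theorem C, in its rank form, to a subgroup $H\le G$. Conclusion 1 gives a free subgroup of rank two, which is undistorted in $G$ by the Milnor–Švarc lemma.

Otherwise we have a finite-index subgroup $H_0$, a map $\chi:H_0\to\mathbb R^n$ and a constant $D$ as in conclusion 2. For $R\ge0$, put
$$Q_R=\{h\in H_0:\|\chi(h)\|_\infty\le R\}.$$
This set is symmetric. Each finite non-empty symmetric subset $S\subset Q_R$ has $\lambda(S)\le R+D$. By Lemma 5.1, some point is moved at most $R+D+1$ by all elements of $S$. By (5.1), $|S|\le\pi(R+D+1+2\rho)$. Hence **every $Q_R$ is finite**.

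Homogeneous quasimorphisms are bounded on commutators. So $H_0$ has only finitely many commutators, and its commutator subgroup is finite by a theorem of Baer (see [Ro]). In particular $H_0$ is amenable, so its homogeneous quasimorphisms are homomorphisms.

Since the sets $Q_R$ are finite, the homomorphism $\chi$ has finite kernel and discrete image. Thus $H_0$ has a finite normal subgroup with quotient $\mathbb Z^j$, where $j\le n$. It follows that $H$ is virtually $\mathbb Z^j$. ∎

## 6. Integer-valued metrics and Garside lattices

**Lemma 6.1.** *Let $X$ have an integer-valued metric of $0$-rank at most $n$. If $S=S^{-1}$ is a finite non-empty set of isometries with $\lambda(S)<1/(2n)$, then $S$ generates a group with bounded orbits.*

*Proof.* Take $\varphi$ from Lemma 5.1, with $t<1/(2n)$. We first show that $x\mapsto\operatorname{dist}(\varphi(x),\mathbb Z)$ takes at most $n$ values.

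Suppose it takes distinct values $\theta_1,\dots,\theta_m$ at points $a_1,\dots,a_m$. Choose $\epsilon>0$ such that these values differ pairwise by more than $2\epsilon$. By extremality, there are points $b_i$ with $d(a_i,b_i)>\varphi(a_i)+\varphi(b_i)-\epsilon$. Put
$$r_i=\varphi(a_i),\qquad s_i=d(a_i,b_i)-r_i>\varphi(b_i)-\epsilon.$$
Both weights are at distance $\theta_i$ from $\mathbb Z$.

Let $z,z'$ be entries of different pairs, with weights $w,w'$. Then $w+w'$ is at distance more than $2\epsilon$ from $\mathbb Z$. The integer $d(z,z')$ satisfies
$$d(z,z')\le\varphi(z)+\varphi(z')<w+w'+2\epsilon,$$
so $d(z,z')<w+w'$. We have a frame, and hence $m\le n$.

Thus $\varphi$ takes at most $2n$ values modulo $1$. Some open arc of $\mathbb R/\mathbb Z$ of length $1/(2n)$ contains none of them. Let $\theta\in[0,1)$ represent a point of this arc.

Since $|\varphi(sx)-\varphi(x)|<1/(2n)$ for $s\in S$, the function $\lceil\varphi-\theta\rceil$ is $S$-invariant. So $\varphi$ is bounded on the orbit of $o$. As $d(o,ho)\le\varphi(o)+\varphi(ho)$, this orbit is bounded. ∎

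### Proof of Theorem D

We use only that the $0$-rank is at most $n$. If conclusion 1 of Theorem C fails, we have a homomorphism $\chi:G_0\to\mathbb R^n$ with $\lambda(S)\le\max_S\|\chi\|_\infty$. By Lemma 6.1, every finitely generated subgroup of its kernel has bounded orbits.

If $\|\chi(g)\|_\infty<1/(2n)$, the same lemma shows that $g$ has bounded orbits, so $\|\chi(g)\|_\infty=\tau(g)=0$. Thus the image of $\chi$ is discrete, and is isomorphic to $\mathbb Z^j$ with $j\le n$. ∎

### The metric on a Garside lattice

Let $(L,\sigma)$ be a Garside lattice of height at most $n$. Put
$$e(x,y)=\min\{m\in\mathbb Z:x\le\sigma^my\},\qquad d(x,y)=\max\big(e(x,y),e(y,x)\big).$$
If $x\le\sigma^my$ and $y\le\sigma^{m'}x$, then $m+m'\ge0$. So the minimum exists, and $d$ is an integer-valued metric. This is the metric used to associate a Helly graph to a lattice; see [Ha].

**Lemma 6.2.** *The space $(L,d)$ has $0$-rank at most $n$, and every non-empty bounded subset of $L$ has a join.*

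*Proof.* Take a frame $(a_i,b_i)_{i=1}^m$. After exchanging the two entries of some pairs, we have
$$e(a_i,b_i)=r_i+s_i,\qquad e(a_i,b_j)<r_i+s_j\quad(i\ne j).$$
Write $r_i=R_i+\theta_i$ and $s_i=S_i-\theta_i$, with $R_i,S_i\in\mathbb Z$ and $\theta_i\in[0,1)$. Reorder the pairs so that $\theta_1\le\dots\le\theta_m$. Put $x_i=\sigma^{-R_i}a_i$ and $y_i=\sigma^{S_i}b_i$. Since $e$ is integer-valued,
$$x_i\le y_j\ \text{ for all }i,j,\qquad x_i\le\sigma^{-1}y_j\ \text{ for }i<j,\qquad x_j\not\le\sigma^{-1}y_j.$$
Let $z_0=\sigma^{-1}(y_1\wedge\dots\wedge y_m)$ and $z_j=z_{j-1}\vee x_j$. All the $z_j$ lie in $[z_0,\sigma z_0]$. We have $z_{j-1}\le\sigma^{-1}y_j$ but $z_j\not\le\sigma^{-1}y_j$. So $z_0<z_1<\dots<z_m$, and $m\le n$.

For the second assertion, we show by induction on $m\ge0$ that every ascending sequence $(x_i)$ in an interval $[x,\sigma^mx]$ is eventually constant. The case $m=0$ is clear. For $m\ge1$, the height bound shows that $x_i\wedge\sigma x$ is eventually equal to some $s$. From then on,
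$$s\le x_i\le\sigma^{m-1}x_i\wedge\sigma^mx=\sigma^{m-1}s,$$
and the induction hypothesis applies.

A bounded set lies in such an interval. So among the joins of its finite non-empty subsets there is a maximal one, and this is the join of the whole set. ∎

### Proof of Theorem B

The action preserves $d$. A subgroup with a bounded orbit fixes the join of that orbit, so it is trivial because the action is free.

Let $H\le G$ contain no non-abelian free group. By Lemma 6.2, Theorem D applies to $H$ in its rank form. Every finitely generated subgroup of the kernel in that theorem is trivial, so the kernel is trivial. Hence $H$ is virtually $\mathbb Z^j$ with $j\le n$.

A Garside group with Garside element $\Delta$ is a lattice under the prefix order. Right multiplication by $\Delta$ is an automorphism $\sigma$ of this lattice, and it commutes with the free action by left multiplication. This is a Garside lattice in our sense whenever chains in $[1,\Delta]$ have bounded length, and in particular for Garside groups of finite type.

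McCammond and Sulway [MS, Theorems A–C] embed every irreducible Artin group of Euclidean type in a group with a Garside structure of infinite type. Its interval $[1,\Delta]$ is the lattice determined by the minimal weighted factorisations of a Coxeter element. The weights are bounded below by a positive constant, so chains in this interval have bounded length. The first part of the theorem therefore applies. Reducible Euclidean types follow because a finite product of Garside lattices is a Garside lattice. ∎
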